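# Local Circular Law for Sparse Random Matrices down to Bounded Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local circular law describes the eigenvalues of a non-Hermitian random matrix on all scales above $N^{-1/2}$. We prove it for i.i.d. matrices with about $d$ nonzero entries per row, as soon as $d$ exceeds a large constant, at any point away from the origin and the unit circle. The expected error on scale $r$ is $N^{\varepsilon}/(Nr^2)+1/d$. The term $1/d$ has the right order, and it disappears if the uniform density is replaced by a density defined through a cavity equation. In particular, the limiting spectral law of a directed Erdős–Rényi graph of large fixed degree is valid up to scale $N^{-1/2+\varepsilon}$.

**AMS Subject Classification:** 60B20, 15B52, 05C80

*Keywords:* local circular law, sparse matrices, cavity equation.

## 1. Introduction

Let $M$ be an $N\times N$ matrix with independent entries of variance $1/N$ and eigenvalues $\mu_1,\dots,\mu_N$. For complex Gaussian entries, Ginibre [13] computed the joint law of the $\mu_j$, from which one sees that they fill the unit disk uniformly. For other distributions this circular law rests on Girko's Hermitization [14],
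$$\sum_j h(\mu_j)=\frac1{4\pi}\int\Delta h(z)\,\log\det\big((M-z)^*(M-z)\big)\,\mathrm{dA}(z).\tag{1.1}$$
Here $h\in C^2_c(\mathbb C)$ and $\mathrm{dA}$ is the Lebesgue measure. The singularity of the logarithm was first controlled by Bai [5], and Tao and Vu [26] reached the optimal second moment assumption.

Bourgade, Yau and Yin [9] proved a local version for entries with subexponential decay. Away from the unit circle, the law holds on any scale $r\ge N^{-1/2+\varepsilon}$, with error $N^\varepsilon/(Nr^2)$. This was extended to the edge [10, 27], to variance profiles [2], and to weaker moment conditions [15]. All these results concern dense matrices.

Suppose now that a row has about $d$ nonzero entries. The global picture is well understood. After work of Basak and Rudelson [6] and others, Rudelson and Tikhomirov [23] proved the circular law whenever $d\to\infty$. For Bernoulli entries and fixed $d$, Sah, Sahasrabudhe and Sawhney [25] proved convergence to a different limit $\mu^{(d)}$.

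Local results have required $d$ to grow. For $d\ge N^{\varepsilon}$, He [16] proved a local law and universality at the edge, and Osman [20] proved bulk universality for complex entries. Green function estimates and eigenvector delocalization are available for logarithmic and polylogarithmic degrees, by Alt and Timhadjelt [3] and Henheik and Knowles [17]. See [28] for undirected graphs of diverging degree.

Here we prove the local law up to scale $N^{-1/2+\varepsilon}$ for all $d_0\le d\le N$, where $d_0$ is a constant. To our knowledge, no local law for the eigenvalues was available at bounded degree. There are two difficulties.

First, the diagonal entries of the Green function do not concentrate, so the scalar self-consistent equation of [9] fails. We show that their empirical distribution solves a cavity equation, of the type found in [7, 21], with error $1/(N\eta)+1/\sqrt{dN}$. The main inputs are an unconditional bound on resonances and a contraction for the fourth moment of the off-diagonal entries.

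Second, the available bounds on the smallest singular value of $M-z$ are too weak. The bound $e^{-C\log^3N}$ of [23] has failure probability $d^{-c}$. The method of [25] gives $\exp(-N^{1/2+o(1)})$, with failure probability $(\log N)^{-c}$. We obtain a polynomially small failure probability by using the dependence on $z$. An exponentially small singular value at a generic point persists at many nearby points, and this imposes many linear conditions on a single row.

The result has limits. We do not treat the unit circle, and $d_0$ depends on $\varepsilon$. The entries are identically distributed, and the error is bounded in expectation, whereas [9] allows distinct distributions and gives probability $1-N^{-D}$. We do not claim that the second error term in (2.5) below is optimal.

## 2. The local circular law

Let $M$ have i.i.d. real or complex entries, whose law may depend on $N$. Write $X=M-\mathbb EM=(x_{ij})$ and $x=x_{11}$. We assume that for some $d\in[1,N]$ and fixed constants $C_0,C_p\geq 1$,
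$$\mathbb E|x|^2=N^{-1},\qquad \mathbb E|x|^p\le C_pN^{-1}d^{\,1-p/2}\quad(p\ge3),\tag{2.1}$$
$$\mathbb P(M_{11}\ne0)\le C_0d/N,\qquad|\mathbb EM_{11}|\le1.\tag{2.2}$$
The case $d=N$ covers dense matrices with all moments finite. The main sparse example is the *directed Erdős–Rényi graph*: $M=\mathcal A/\sqrt{d(1-d/N)}$, where $\mathcal A$ has Bernoulli$(d/N)$ entries and $d\le N/2$.

We now define the reference density. Let $\Pi=N\cdot\mathrm{Law}(|x|^2)$. For a probability measure $\nu$ on $[0,\infty)$, put $\Sigma(\nu)=\sum_lu_la_l$. Here the $u_l$ form a Poisson process of intensity $\Pi$, and the $a_l$ are independent with law $\nu$. For $0<t<1$, the *cavity equation* is
$$\nu=\mathrm{Law}\Big(\frac{\mathsf B}{\mathsf A\mathsf B+t}\Big),\qquad \mathsf A,\mathsf B\text{ independent copies of }\Sigma(\nu).\tag{2.3}$$
Suppose $t$ is away from $0$ and $1$ and $d$ is large. We show in Section 4 that iterating (2.3) from the point mass at $\sqrt{1-t}$ produces a solution, and that $\mathfrak n(t)=\mathsf E[t/(\mathsf A\mathsf B+t)]$ is then Lipschitz. Set
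$$\rho(z)=\pi^{-1}\mathfrak n'(|z|^2)\quad(|z|<1),\qquad\rho(z)=0\quad(|z|>1).\tag{2.4}$$

**Theorem 2.1.** *Fix $\tau,\varepsilon,C_f>0$. There are constants $d_0$ and $C$ such that the following holds whenever (2.1) and (2.2) hold with $d\ge d_0$. Let $|z_0|\ge\tau$, $\big||z_0|-1\big|\ge\tau$ and $N^{-1/2}\le r\le\tau/2$. Let $f\in C^2$ be supported in the unit disk $\mathbb D$, with $\|\Delta f\|_\infty\le N^{C_f}\|\Delta f\|_1$, and put $f_{z_0}(z)=r^{-2}f((z-z_0)/r)$. Then*
$$\mathbb E\Big|\frac1N\sum_jf_{z_0}(\mu_j)-\int f_{z_0}\rho\,\mathrm{dA}\Big|\le CN^\varepsilon\Big(\frac1{Nr^2}+\frac1{\sqrt{dNr^2}}\Big)\|\Delta f\|_1,\tag{2.5}$$
$$\mathbb E\Big|\frac1N\sum_jf_{z_0}(\mu_j)-\frac1\pi\int_{\mathbb D}f_{z_0}\,\mathrm{dA}\Big|\le C\Big(\frac{N^\varepsilon}{Nr^2}+\frac1d\Big)\|\Delta f\|_1.\tag{2.6}$$

The first term in (2.6) is the error of [9]. By (4.5) below, the deviation of $\rho$ from $1/\pi$ has exact order $1/d$ for the Erdős–Rényi graph.

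**Corollary 2.2.** *Consider the directed Erdős–Rényi graph with $d\ge d_0(\tau,\varepsilon)$. Let $\mathcal D$ be a disk with center $z_0$ and radius $r$, where $\tau\le|z_0|\le1-\tau$ and $N^{-1/2+\varepsilon}\le r\le\tau/4$. Then, as $N\to\infty$,*
$$\frac{\#\{j:\mu_j\in\mathcal D\}}{N\int_{\mathcal D}\rho\,\mathrm{dA}}\longrightarrow1\quad\text{in }L^1.$$
*The denominator can be replaced by $Nr^2$ if $d\to\infty$, at any rate. It can be replaced by $N\mu^{(d)}(\sqrt d\,\mathcal D)$ if $d$ is fixed.*

The origin has to be excluded. For $d=o(\log N)$ the matrix $\mathcal A$ has $N^{1-o(1)}$ zero rows, and hence at least that many zero eigenvalues.

## 3. Hermitization and local Green function estimate

After halving $\tau$, we work in the annulus $\mathbb A=\{\tau\le|z|\le1-\tau\}$, and we write $t=|z|^2$. Constants $c,C$ may depend on the fixed parameters, but never on $N$ or $d$. We always take $d$, and therefore $N$, sufficiently large.

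For $Y=X-z$ and $\eta>0$, define
$$\mathcal H=\begin{pmatrix}\eta&Y\\-Y^*&\eta\end{pmatrix},\qquad G=\mathcal H^{-1}=\begin{pmatrix}P&-R^*\\R&Q\end{pmatrix}.$$
Thus $P=\eta(YY^*+\eta^2)^{-1}$, $Q=\eta(Y^*Y+\eta^2)^{-1}$ and $R=(Y^*Y+\eta^2)^{-1}Y^*$. Put
$$m=\tfrac1N\operatorname{Tr}P=\tfrac1N\operatorname{Tr}Q,\qquad g=-\tfrac1N\operatorname{Tr}R,\qquad\mathcal L(z,\eta)=\log\det(Y^*Y+\eta^2).$$
Then $\partial_\eta\mathcal L=2Nm$ and $\partial_z\mathcal L=Ng$.

Given two probability measures $\nu,\nu'$ and $\eta\geq0$, take independent variables $\mathsf A=\eta+\Sigma(\nu)$ and $\mathsf B=\eta+\Sigma(\nu')$. The symbol $\mathsf E$ denotes expectation over these variables only. Set
$$\mathsf D=\mathsf A\mathsf B+t,\qquad\mathcal T(\nu,\nu')=\mathrm{Law}(\mathsf B/\mathsf D).$$
Let $\nu_*$ be the solution of $\nu=\mathcal T(\nu,\nu)$ constructed in Proposition 4.2. Let $m_*$ be its mean, and let $g_*=\bar z\,\mathsf E[1/\mathsf D]$ for $\nu=\nu'=\nu_*$.

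**Theorem 3.1** (Strong local Green function estimate)**.** *Let $X$ have centered i.i.d. entries satisfying (2.1) with $d\ge d_0(\tau,\varepsilon)$. For $z\in\mathbb A$ and $N^{-1+\varepsilon}\le\eta\le1$,*
$$\mathbb E|m-m_*|+\mathbb E|g-g_*|\le CN^\varepsilon\Big(\frac1{N\eta}+\frac1{\sqrt{dN}}\Big),\qquad\mathbb P(m>2)\le e^{-N^c}.$$

Smaller values of $\eta$ are handled by the next result. Let $\sigma_1\le\dots\le\sigma_N$ be the singular values of $M-z$.

**Theorem 3.2** (Small singular values)**.** *Assume (2.1) and (2.2) with $d\ge d_0$. Let $z\in\mathbb A$ be random, independent of $M$, with density at most $N^{C_f}$. For $1\le q<N$ and $0<K\le N\log N$,*
$$\mathbb P\big(\sigma_q\le e^{-K}\sigma_{q+1}\big)\le\frac{C\log^3N}K,\qquad\mathbb E\log\frac{\sigma_{q+1}}{\sigma_q}\le C\log^4N.$$

## 4. Properties of $\rho$ and $m_*$

In this section $\Pi$ may be any finite measure on $[0,\infty)$ with $\int u\,\mathrm d\Pi=1$ and $\int u^n\,\mathrm d\Pi\le C_{2n}d^{1-n}$ for $n\geq2$.

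Let $F(s)=s/(s^2+t)$. For $\eta\ge0$, let $m_{\rm c}$ be the unique positive solution of the dense equation $m_{\rm c}=F(m_{\rm c}+\eta)$. With $s_{\rm c}=m_{\rm c}+\eta$, this reads $s_{\rm c}^2+t=1+\eta/m_{\rm c}$. Hence $s_{\rm c}^2+t\ge1$, $s_{\rm c}\ge\sqrt\tau$ and $m_{\rm c}\le\min(1,1/\eta)$.

Put $c_1=\sqrt\tau/4$. Since $F'(s)=(t-s^2)/(s^2+t)^2$, there are $c_0,\kappa\in(0,c_1)$, depending only on $\tau$, such that
$$|F'(s)|\le1-c_0\quad\text{and}\quad s\ge2c_1\qquad\text{whenever }|s-s_{\rm c}|\le2\kappa.\tag{4.1}$$
In particular $m_{\rm c}$ is Lipschitz in $(t,\eta)$.

Fix an integer $k$ larger than a sufficiently large absolute constant, and put $V=8c_1^{-k}/c_0$. Write $\bar\nu$ for the mean of $\nu$. For $\eta\le1$, let $\mathcal M$ be the set of probability measures on $[0,\infty)$ with
$$|\bar\nu-m_{\rm c}|\le2\kappa,\qquad\int a^k\,\nu(\mathrm da)\le(4/\tau^2)^kV.$$
As in the contraction method [22], we use a distance of Zolotarev type. Let $\mathcal F$ consist of the $\phi\in C^6[0,\infty)$ with $\phi(0)=0$, $|\phi'(0)|\le1$ and $|\phi^{(n)}|\le1$ for $2\le n\le6$. Define $\|\nu-\tilde\nu\|=\sup_{\phi\in\mathcal F}|\int\phi\,\mathrm d(\nu-\tilde\nu)|$.

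**Lemma 4.1.** *Let $H(A,B,t)$ be $1/D$, $\phi(B/D)$ or $\phi(A/D)$, where $D=AB+t$ and $\phi\in\mathcal F$. For $\eta\le1$ and measures with bounded $k$-th moments, write*
$$\mathsf EH(\mathsf A,\mathsf B,t)=H(\bar\nu+\eta,\bar\nu'+\eta,t)+\mathcal R_H(\nu,\nu',t,\eta).$$
*Then $\mathcal R_H$ and its Lipschitz constant in all four arguments are bounded by $C/d$.*

*Proof.* We have
$$\partial_A^n(B/D)=(-1)^nn!\,(B/D)^{n+1},\qquad\partial_B^n(B/D)=(-1)^{n-1}n!\,tA^{n-1}D^{-n-1}.$$
Also $D\ge\tau^2$, $AB\le D$ and $|\phi'(u)|\le1+u$. It follows that all derivatives of $H$ up to order six grow polynomially, and that
$$|\partial_A^nH|\le C(1+B)^{12},\qquad|\partial_B^nH|\le C(1+A)^{12}\qquad(2\le n\le6).\tag{4.2}$$
The $n$-th cumulant of $\mathsf A$ is $\int u^n\mathrm d\Pi\int a^n\mathrm d\nu\le Cd^{1-n}$ for $2\le n\le k$. So the central moments of $\mathsf A$ and $\mathsf B$ up to order $k$ are $O(1/d)$. Taylor's formula gives $|\mathcal R_H|\le C/d$. For each first derivative $\partial H$ it also gives
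$$\mathsf E\,\partial H(\mathsf A,\mathsf B,t)=\partial H(\bar\nu+\eta,\bar\nu'+\eta,t)+O(1/d).\tag{4.3}$$

Now interpolate linearly between two sets of arguments, and differentiate the series for the compound Poisson law. The variation of $\nu$ contributes $\int\chi\,\mathrm d(\nu-\tilde\nu)$ to the derivative of $\mathsf EH$, where
$$\chi(a)=\int\mathsf E\big[H(\mathsf A+ua,\mathsf B,t)-H(\mathsf A,\mathsf B,t)\big]\,\Pi(\mathrm du).$$
Here $\chi'(0)=\mathsf E\,\partial_AH$, and $|\chi^{(n)}|\le C/d$ for $2\le n\le6$ by (4.2). So this contribution equals $\mathsf E\,\partial_AH$ times the difference of the means, up to $C\|\nu-\tilde\nu\|/d$. The same holds for $\nu'$. The variables $t$ and $\eta$ contribute expectations of first derivatives. Subtracting the derivative of $H(\bar\nu+\eta,\bar\nu'+\eta,t)$ and using (4.3) proves the claim. ∎

**Proposition 4.2.** *Let $z\in\mathbb A$ and $0\le\eta\le1$.*

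*(i) The map $\nu\mapsto\mathcal T(\nu,\nu)$ has a unique fixed point $\nu_*\in\mathcal M$. Its iterates converge to $\nu_*$ from any point of $\mathcal M$.*

*(ii) If $\nu,\nu'\in\mathcal M$, then $\|\nu-\nu_*\|+\|\nu'-\nu_*\|\le C\mathcal E$, where*
$$\mathcal E=\|\nu'-\mathcal T(\nu,\nu')\|+\|\nu-\mathcal T(\nu',\nu)\|+|\bar\nu-\bar\nu'|.\tag{4.4}$$

*(iii) The measure $\nu_*$ is Lipschitz in $(t,\eta)$, and $|\rho-1/\pi|\le C/d$ almost everywhere on $\mathbb A$. With $\varkappa=\int u^2\mathrm d\Pi$,*
$$\mathfrak n(t)=t+\varkappa\,t(1-t)+O(d^{-2}).\tag{4.5}$$

*Proof.* (i) Let $\nu\in\mathcal M$. By (4.1) and Lemma 4.1, the mean of $\mathcal T(\nu,\nu)$ is within $2(1-c_0)\kappa+C/d$ of $m_{\rm c}$. We have $\mathsf B/\mathsf D\le\min(1/\mathsf A,\mathsf B/t)$, and the event $\mathsf A<c_1$ has probability at most $C/d$. By independence, the $k$-th moment of $\mathcal T(\nu,\nu)$ is at most $c_1^{-k}+C/d$. Thus $\mathcal M$ is invariant.

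Suppose two measures in $\mathcal M$ are at distance $\Delta$ and their means differ by $\delta$. By Lemma 4.1, the corresponding quantities for their images satisfy
$$\delta'\le(1-c_0)\delta+C\Delta/d,\qquad\Delta'\le C\delta+C\Delta/d.$$
So the map contracts the metric $\delta+d^{-1/2}\Delta$. The space $\mathcal M$ is complete, because it is weakly compact and the functions in $\mathcal F$ are uniformly integrable on it. This proves (i).

(ii) Put $\delta=|\bar\nu'-m_*|$ and $\Delta=\|\nu-\nu_*\|+\|\nu'-\nu_*\|$. Since $|\bar\nu-\bar\nu'|\le\mathcal E$, the same computation gives
$$\delta\le(1-c_0)\delta+C\Delta/d+C\mathcal E,\qquad\Delta\le C\delta+C\Delta/d+C\mathcal E.$$
Hence $\Delta\le C\mathcal E$.

(iii) Lemma 4.1 and (4.1) give $|m_*-m_{\rm c}|\le C/d$. So the fixed point at nearby parameters belongs to $\mathcal M$, and its error (4.4) is at most $C$ times the change of parameters. The Lipschitz property follows from (ii).

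At $\eta=0$ we have $m_*=m_*/(m_*^2+t)+\mathcal R_{B/D}$. Therefore
$$\mathfrak n(t)/t=\mathsf E[1/\mathsf D]=1-\mathcal R_{B/D}/m_*+\mathcal R_{1/D}.$$
By Lemma 4.1, $\mathfrak n'=1+O(1/d)$.

Finally, $\operatorname{Var}\mathsf A=\varkappa\int a^2\mathrm d\nu_*=\varkappa m_{\rm c}^2+O(d^{-2})$, and the higher central moments are $O(d^{-2})$. Since $m_{\rm c}^2=1-t$, Taylor's formula gives $\mathcal R_{B/D}=\varkappa m_{\rm c}^3(m_{\rm c}^2-t)$ and $\mathcal R_{1/D}=2\varkappa m_{\rm c}^4$, up to $O(d^{-2})$. This yields (4.5). ∎

## 5. Proof of Theorem 2.1, local circular law in the bulk

In this section we assume Theorems 3.1 and 3.2. Let $\varepsilon$ be small and $h=f_{z_0}$, so that $\|\Delta h\|_1=r^{-2}\|\Delta f\|_1$. Writing $f$ as the logarithmic potential of $\Delta f$ gives
$$\|\nabla h\|_1\le Cr\|\Delta h\|_1,\qquad\|f\|_1\le C\|\Delta f\|_1,\qquad\|f\|_\infty\le C\log N\,\|\Delta f\|_1.\tag{5.1}$$

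**Inside the disk.** Here $h$ is supported in $\mathbb A$. For $0<\eta_1<r$, integration by parts gives
$$\frac1{4\pi N}\int\Delta h\,\mathcal L(\cdot,\eta_1)=-\frac1\pi\int\partial_{\bar z}h\;g(\cdot,\eta_1)=-\frac1\pi\int\partial_{\bar z}h\;g(\cdot,r)-\frac1{2\pi}\int\Delta h\int_{\eta_1}^rm\,\mathrm d\eta.\tag{5.2}$$

The second equality also holds for $(m_*,g_*)$. Indeed, consider an $N'\times N'$ matrix whose i.i.d. entries equal $x$ with probability $N/N'$ and vanish otherwise. It satisfies (2.1) and has the same cavity equation. Apply (5.2) and Theorem 3.1 to it, and let $N'\to\infty$.

Now let $\eta_1\to0$ and use $\partial_{\bar z}g_*(z,0)=\mathfrak n'(t)$. We obtain
$$\int h\rho=-\frac1\pi\int\partial_{\bar z}h\;g_*(\cdot,r)-\frac1{2\pi}\int\Delta h\int_0^rm_*\,\mathrm d\eta.$$
Subtract this from (5.2) with $\eta_1=N^{-1+\varepsilon}$. By Theorem 3.1 and (5.1),
$$\mathbb E\Big|\frac1{4\pi N}\int\Delta h\,\mathcal L(\cdot,\eta_1)-\int h\rho\Big|\le CN^{2\varepsilon}\Big(\frac1N+\frac r{\sqrt{dN}}\Big)\|\Delta h\|_1.$$

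Let $\mathcal L^M$ be defined as $\mathcal L$, with $M$ in place of $X$. Let $z$ be random with density $|\Delta h|/\|\Delta h\|_1\le N^{C_f+1}$. By (1.1), the bound (2.5) follows, after renaming $\varepsilon$, once we show
$$\mathbb E\big|\mathcal L^M(z,0)-\mathcal L(z,\eta_1)\big|\le CN^{3\varepsilon}.\tag{5.3}$$

Since $M-X$ has rank at most one, the singular values of $M-z$ and $X-z$ interlace. Hence
$$\mathbb E|\mathcal L^M(z,\eta_1)-\mathcal L(z,\eta_1)|\le C\log N,\qquad\sum_j\frac{\eta_1^2}{\sigma_j^2+\eta_1^2}\le N\eta_1m+1.$$
It remains to bound $\mathcal L^M(z,\eta_1)-\mathcal L^M(z,0)=\sum_j\log(1+\eta_1^2/\sigma_j^2)$. Its second moment is at most $N^C$, because $\mathcal L^M(z,0)=2\sum_j\log|z-\mu_j|$. So the event $m>2$ is negligible.

When $m\le2$, the terms with $\sigma_j\ge\eta_1$ contribute at most $6N^\varepsilon$. There are fewer than $q=\lfloor6N^\varepsilon\rfloor+1$ other terms, and each is at most $1+2\log(\sigma_q/\sigma_1)$. Theorem 3.2 gives $\mathbb E\log(\sigma_q/\sigma_1)\le Cq\log^4N$, and (5.3) follows.

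**Outside the disk.** We use the reversed characteristic polynomial, as in [8]. Let $|y|=(1+\tau/2)^{-1}$. Distinct multilinear monomials in the entries of $X$ are orthogonal, so
$$\mathbb E|\det(1-yX)|^2=\sum_j|y|^{2j}\binom Nj\frac{j!}{N^j}\le C.$$
The determinant is affine in each entry, so each cofactor has second moment at most $CN$. Expanding in the rank one matrix $\mathbb EM$ gives $\mathbb E|\det(1-yM)|^2\le N^C$. By Jensen's formula, $\mathbb E\,\#\{j:|\mu_j|\ge1+\tau\}\le C\log N$. With (5.1), this gives (2.5).

Finally, (2.6) follows from (2.5) with $\varepsilon/2$, Proposition 4.2(iii), (5.1), and the inequality $N^{\varepsilon/2}(dNr^2)^{-1/2}\le N^\varepsilon/(Nr^2)+1/d$. ∎

*Proof of Corollary 2.2.* Bound the indicator of $\mathcal D$ above and below by rescalings of fixed smooth functions, and apply (2.5) with $\varepsilon/2$. Since $\rho=1/\pi+O(1/d)$, this proves the first two claims.

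For fixed $d$, let $\rho_\infty$ be the density associated with $\Pi_\infty=d\,\delta_{1/d}$. The variables $\Sigma(\nu)$ for $\Pi$ and $\Pi_\infty$ can be coupled within $O(d/N)$ in $L^2$. By Proposition 4.2(ii), the two functions $g_*$ differ by $O(d/N)$. Hence $\int f_{z_0}(\rho-\rho_\infty)=O(d/(Nr))$, and we may replace $\rho$ by $\rho_\infty$.

By [25, Theorem 1.1], the spectral measure of $\mathcal A$ converges in probability to $\mu^{(d)}$. Taking $r$ fixed identifies $\rho_\infty$ with the density of the rescaled $\mu^{(d)}$ on $\mathbb A$. ∎

## 6. Weak local Green function estimate

Let $z\in\mathbb A$ and $N^{-1+\varepsilon}\le\eta\le6/\kappa$. Put
$$\Lambda=\frac1{N\eta},\qquad T=\Lambda^{-1/k},\qquad T'=\frac{4T}{\tau^2},\qquad\Psi(u)=u\,(u\wedge T)^{k-1}.$$
Our control parameter is
$$\Theta=\frac1N\sum_j\theta_j,\qquad\theta_j=\frac{|P_{jj}-m_{\rm c}|}\kappa+\frac{\Psi(P_{jj})+\Psi(Q_{jj})}V.$$

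**Theorem 6.1** (Weak local Green function estimate)**.** *The event $\Omega=\{\Theta\le1-c_0/6\}$ has probability at least $1-e^{-N^c}$.*

### 6.1 Identities for Green functions and their minors

We view $\mathcal H$ and $G$ as $N\times N$ arrays of $2\times2$ blocks $\mathcal H_{ij}$ and $G_{ij}$. A superscript $(I)$ means that the rows and columns of $Y$ indexed by $I$ are removed, and that the Green function is extended by zeros. Averages keep the normalization $1/N$. We write $\mathbb E_i$ for the expectation over row $i$ and column $i$. All statements in Sections 6.1 and 6.2 apply equally to minors.

Since $GG^*=G^*G=\eta^{-1}\mathrm{diag}(P,Q)$, we have
$$Q^2+RR^*=\frac Q\eta,\qquad P^2+R^*R=\frac P\eta,\qquad\sum_j\|G_{ij}\|^2\le\frac{2\|G_{ii}\|}\eta.\tag{6.1}$$
Also $\|G\|\le1/\eta$ and $\|G_{ij}\|=\|G_{ji}\|$. The usual resolvent identities are
$$G_{jl}-G^{(i)}_{jl}=G_{ji}G_{ii}^{-1}G_{il},\qquad G_{ij}=-G_{ii}\sum_{l\ne i}\mathcal H_{il}G^{(i)}_{lj}\quad(j\ne i).\tag{6.2}$$
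The matrix $G-G^{(i)}$ has rank at most two, so its trace norm is at most $4/\eta$. As $\Psi$ is $kT^{k-1}$-Lipschitz and $T^{k-1}\Lambda=1/T$, we get
$$\frac1N\sum_j\|G_{jj}-G_{jj}^{(i)}\|\le4\Lambda,\qquad|\Theta-\Theta^{(i)}|\le\lambda:=C/T.\tag{6.3}$$

Let $y$ and $y'$ be row $i$ and column $i$ of $X$, without the entry $x_{ii}$. Define
$$A=\eta+yQ^{(i)}y^*,\qquad B=\eta+y'^*P^{(i)}y',\qquad w=z-x_{ii}+yR^{(i)}y'.$$
Given the minor, $A$ and $B$ are independent. Schur's formula reads
$$G_{ii}=\begin{pmatrix}A&-w\\\bar w&B\end{pmatrix}^{-1}=\frac1{AB+|w|^2}\begin{pmatrix}B&w\\-\bar w&A\end{pmatrix}.\tag{6.4}$$
We call $\mathcal B_i=\{|w-z|>\tau/2\}$ the resonant event. The following bound needs no a priori information.

**Lemma 6.2.** *We have $\mathbb E_i\big[\|G_{ii}\|\mathbf 1_{\mathcal B_i}\big]\le C\Lambda$.*

*Proof.* Condition on the minor and on $y$. By (6.1), the mean of $|w-z|^2$ is $N^{-1}(1+\|yR^{(i)}\|^2)\le\Lambda A$. Markov's inequality gives $\mathbb E_i[A^{-1}\mathbf 1_{\mathcal B_i}]\le4\Lambda/\tau^2$. Conditioning on $y'$ gives the same bound with $B$. The Hermitian part of $G_{ii}^{-1}$ is $\mathrm{diag}(A,B)$, so $\|G_{ii}\|\le1/A+1/B$. ∎

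### 6.2 Estimates for one vertex

Put $a_j=Q_{jj}\wedge T'$ and $b_j=P_{jj}\wedge T'$. Split $A=A_0+A_1+A_2$, where
$$A_0=\eta+\sum_j|x_{ij}|^2a_j^{(i)},\qquad A_1=\sum_{j\ne l}x_{ij}Q^{(i)}_{jl}\bar x_{il},\qquad A_2=\sum_j|x_{ij}|^2\big(Q_{jj}^{(i)}-T'\big)_+.$$
Split $B$ in the same way. Let $\mathcal G_i=\mathcal B_i^c\cap\{A\le T,\ B\le T\}$, and let $s=\eta+m^{(i)}=\mathbb E_iA=\mathbb E_iB$.

**Lemma 6.3.** *On the event $\Theta^{(i)}\le1$, the following bounds and their analogues for $B$ hold:*
$$\operatorname{Var}_iA_0\le C/d,\qquad\mathbb E_iA_1^2+\mathbb E_i|w-z|^2\le C\Lambda,\qquad\mathbb E_iA_2\le CT\Lambda,\tag{6.5}$$
$$\mathbb E_i\Psi(A)\le C,\qquad\mathbb E_i\big[(1+\|G_{ii}\|)\mathbf 1_{\mathcal G_i^c}\big]\le CT\Lambda,\tag{6.6}$$
$$\mathbb E_i\theta_i\le1-c_0/2.\tag{6.7}$$

*Proof.* The hypothesis gives $|m^{(i)}-m_{\rm c}|\le\kappa$ and $N^{-1}\sum_j\Psi(Q^{(i)}_{jj})\le V$. Then (6.5) follows from (2.1), (6.1) and the inequality $u\mathbf 1(u>T)\le T\Lambda\Psi(u)$.

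Next, $A-\eta$ is the squared norm of a sum of independent centered vectors, whose squared norms are $|x_{ij}|^2Q_{jj}^{(i)}$. Apply Lemma A.1 to $u\mapsto\Psi(u^2)$, and use $\Psi(|x|^2u)\le(|x|^2+|x|^{2k})\Psi(u)$. This gives $\mathbb E_i\Psi(A)\le C$, and hence $\mathbb E_i[A\mathbf 1(A>T)]\le CT\Lambda$. Off $\mathcal B_i$ we have $\|G_{ii}\|\le C(1+A+B)$. With (6.5) and Lemma 6.2, this proves (6.6).

Off $\mathcal B_i$, replace first $B$ by $s$, then $A$ by $s$, and then $w$ by $z$ in (6.4). This gives
$$|P_{ii}-F(s)|\le C\big(|A-s|+|B-s|+|w-z|\big).$$
Put $\delta=d^{-1/2}+\Lambda^{1/2}$. By (4.1), (6.5) and Lemma 6.2,
$$\mathbb E_i|P_{ii}-m_{\rm c}|\le(1-c_0)\kappa+C\delta,\qquad\mathbb P_i(A<c_1)\le C\delta.$$
We always have $P_{ii}\le1/A$, and $P_{ii}\le4B/\tau^2$ off $\mathcal B_i$. By the independence of $A$ and $B$,
$$\mathbb E_i\Psi(P_{ii})\le c_1^{-k}+C\,\mathbb P_i(A<c_1)\,\mathbb E_i\Psi(B)+CT^{k-1}\Lambda\le c_1^{-k}+C\delta+C/T.$$
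The same holds for $Q_{ii}$. By the choice of $V$, we get $\mathbb E_i\theta_i\le1-3c_0/4+C\delta+C/T$, which proves (6.7). ∎

### 6.3 Proof of Theorem 6.1

We adapt the tail bound for bounded size bias couplings [4]. Let $1-c_0/4\le u\le v\le1-\lambda$. By (6.3) and (6.7),
$$u\,\mathbb P(u\le\Theta\le v)\le\frac1N\sum_i\mathbb E\big[\theta_i\mathbf 1(u-\lambda\le\Theta^{(i)}\le v+\lambda)\big]\le\Big(1-\frac{c_0}2\Big)\mathbb P(u-2\lambda\le\Theta\le v+2\lambda).$$
Iterating this $cT$ times gives
$$\mathbb P\big(1-c_0/6\le\Theta\le1-c_0/12\big)\le e^{-cT},\qquad\text{where }T\ge N^{\varepsilon/k}.$$
At $\eta=6/\kappa$ we have $\Theta\le1/2$ deterministically. Moreover, $\Theta$ is $N^C$-Lipschitz in $\eta$. A union bound over a grid of polynomial size shows that, with the stated probability, $\Theta$ does not reach the forbidden interval at any grid point, nor jump over it. We may include the given $\eta$ in the grid. ∎

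## 7. Proof of the strong local Green function estimate

In this section $\eta\le1$ and $\Phi=\Lambda+(dN)^{-1/2}$. We write $u\lesssim v$ if $u\le CT^{k_1}v$ for an absolute exponent $k_1$, which does not depend on $k$.

By (6.3), on $\Omega$ we have $\Theta^{(I)}\le1$ for all $|I|\le2\log^2N$. So Lemma 6.3 applies to all these minors. Since $\|G\|\le N$, the contribution of $\Omega^c$ to any expectation below is negligible, and we omit it.

### 7.1 Off-diagonal entries

Put $\gamma=\varepsilon/k$ and $\psi(u)=\min(u^4,u^{2+\gamma})$. Then
$$\psi(u)\le Tu^2\quad(u\le N),\qquad N\,\mathbb E\psi(|x|u)\le N\,\mathbb E\big(|x|^4+|x|^{2+\gamma}\big)\psi(u)\le Cd^{-\gamma/2}\psi(u).\tag{7.1}$$

**Lemma 7.1.** *We have $\mathbb E\psi(\|G_{12}\|)\lesssim\Phi^2$.*

*Proof.* Let $U_n$ be this expectation for a minor with $n\le\log^2N$ other indices removed. We suppress those indices from the notation. Exchangeability, (6.1), (6.6) and (7.1) give
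$$\mathbb E\big[\psi(\|G_{12}\|)\mathbf 1_{\mathcal G_1^c}\big]\le CT\Lambda\,\mathbb E\big[\|G_{11}\|\mathbf 1_{\mathcal G_1^c}\big]\lesssim\Lambda^2.$$

Let $\alpha$ and $\alpha'$ be the two rows of $\sum_{l\neq1}\mathcal H_{1l}G^{(1)}_{l2}$. Given the minor, $\alpha$ depends only on $y$, and $\alpha'$ only on $y'$. On $\mathcal G_1$, (6.2) and (6.4) give
$$\|G_{12}\|\le C(1+B\wedge T)|\alpha|+C(1+A\wedge T)|\alpha'|.$$
The two factors in each product are conditionally independent, and $\mathbb E_1(1+B\wedge T)^4\le C$ by (6.6). By Lemma A.1,
$$\mathbb E_1\big[\psi(\|G_{12}\|)\mathbf 1_{\mathcal G_1}\big]\le C\psi(\sigma)+C\sum_{l\ne1}\mathbb E_x\psi\big(|x|\,\|G^{(1)}_{l2}\|\big).$$
Here $\sigma^2\le2\Lambda u$ by (6.1), where $u=\|G^{(1)}_{22}\|$. By (7.1), the terms with $l\ne2$ have total expectation at most $Cd^{-\gamma/2}U_{n+1}$.

Consider $\psi(\sigma)$ and the term $l=2$. On the event $\mathcal G_2$ for the minor, we have $u\le CT$. These terms are then at most $CT^2\Lambda^2+CT^4/(dN)$. Off that event they are at most $CT\Lambda u$, by (7.1) and $u\le1/\eta$. By (6.6), this has expectation $\lesssim\Lambda^2$ there.

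Thus $U_n\le\frac12U_{n+1}+CT^{k_1}\Phi^2$ for large $d$. Iterate $\lfloor\log^2N\rfloor$ times and use $U_n\le N^3$. ∎

### 7.2 Averaging the fluctuations

The next lemma is a second moment form of fluctuation averaging; compare [9, Section 7].

**Lemma 7.2.** *If $\phi$ is a $1$-Lipschitz function on $2\times2$ matrices and $|\phi|\le1$, then*
$$\mathbb E\Big|\frac1N\sum_i(1-\mathbb E_i)\phi(G_{ii})\Big|^2\lesssim\Phi^2.$$

*Proof.* Put $Z_i=(1-\mathbb E_i)\phi(G_{ii})$. On $\mathcal G_1$, the block $G_{11}$ differs from the value of (6.4) at $(s,s,z)$ by at most $CT(|A-s|+|B-s|+|w-z|)$. So (6.5) and (6.6) give $\mathbb E|Z_1|^2\lesssim1/d+\Lambda$. Since $\Lambda\geq1/N$, the diagonal terms contribute $\lesssim\Phi^2$.

The operators $\mathbb E_1$ and $\mathbb E_2$ are commuting orthogonal projections. Hence
$$|\mathbb EZ_1\bar Z_2|=\big|\mathbb E\big[(1-\mathbb E_2)Z_1\cdot\overline{(1-\mathbb E_1)Z_2}\big]\big|\le\mathbb E\big|\phi(G_{11})-\phi(G_{11}^{(2)})\big|^2.$$
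On $\mathcal G_2$ we have $\|G_{22}^{-1}\|\le CT$. By (6.2), the integrand is then at most $CT^2\psi(\|G_{12}\|)$, and Lemma 7.1 applies.

Off $\mathcal G_2$, bound the integrand by $2\|G_{11}-G_{11}^{(2)}\|$ and average over the index $1$. By (6.3) and (6.6), this contributes at most $C\Lambda\,\mathbb P(\mathcal G_2^c)\lesssim\Lambda^2$. ∎

### 7.3 The self-consistent equation

Define the empirical measures $\nu=N^{-1}\sum_j\delta_{a_j}$ and $\nu'=N^{-1}\sum_j\delta_{b_j}$. On $\Omega$,
$$\nu,\nu'\in\mathcal M,\qquad|\bar\nu-m|+|\bar\nu'-m|\le CT\Lambda.\tag{7.2}$$
Let $\mathsf A,\mathsf B$ be the associated variables. Put $\mathcal K=[0,T]^2\times\{w:|w-z|\le\tau/2\}$, so that $\mathcal G_i=\{(A,B,w)\in\mathcal K\}$.

**Lemma 7.3.** *On $\Omega$, every $H\in C^6(\mathcal K)$ satisfies*
$$\big|\mathbb E_i(H\mathbf 1_{\mathcal K})(A,B,w)-\mathsf E(H\mathbf 1_{\mathcal K})(\mathsf A,\mathsf B,z)\big|\lesssim\Lambda\|H\|_{C^6}.$$

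*Proof.* Extend $H$ to a $C^6$ function of comparable norm, supported in a unit neighborhood of $\mathcal K\subset\mathbb R^4$. Then $\int|\hat H(\xi)|(1+|\xi|)^3\mathrm d\xi\le CT\|H\|_{C^6}$ by Cauchy–Schwarz and Plancherel.

Both triples leave $\mathcal K$ with probability $\lesssim\Lambda$, by (6.6) and the bound $\mathsf E(\mathsf A^k+\mathsf B^k)\le C$. So we may drop the indicators. With $e_\xi=\exp\mathrm i(\xi_1A+\xi_2B+\operatorname{Re}\bar\xi_3w)$, it suffices to prove
$$|\mathbb E_ie_\xi(A,B,w)-\mathsf Ee_\xi(\mathsf A,\mathsf B,z)|\le C(1+|\xi|)^3T^2\Lambda.\tag{7.3}$$
This is trivial if $|\xi|T'>N/2$, so assume the opposite.

Expand $e_\xi$ around $(A_0,B_0,z)$. By (6.5), the terms $A_2,B_2$ and the second order remainder obey the required bound. For the first order terms, put
$$\varphi_j=\mathbb E_xe^{\mathrm i\xi_1|x|^2a_j^{(i)}},\qquad v_j=\varphi_j^{-1}\,\mathbb E_x\big[xe^{\mathrm i\xi_1|x|^2a_j^{(i)}}\big],$$
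and define $\tilde v_j$ with $\bar x$ in place of the factor $x$. Then $|\varphi_j-1|\le|\xi|T'/N\le1/2$. Since $\mathbb Ex=0$, we also have $|v_j|+|\tilde v_j|\le C|\xi|T/N$. The off-diagonal part of $Q^{(i)}$ has norm at most $1/\eta$. Therefore
$$\big|\mathbb E_i[e^{\mathrm i\xi_1A_0}A_1]\big|=\Big|\prod_j\varphi_j\Big|\,\Big|\sum_{j\ne l}v_jQ^{(i)}_{jl}\tilde v_l\Big|\le\frac{\|v\|\|\tilde v\|}\eta\le C|\xi|^2T^2\Lambda.$$
The terms with $B_1$, with $w-z$ and with its conjugate are bounded in the same way, using $\|P^{(i)}\|,\|R^{(i)}\|\le1/\eta$.

In the main term, $\prod_j\varphi_j$ differs from $\exp\sum_j(\varphi_j-1)$ by at most $\sum_j|\varphi_j-1|^2\le C|\xi|^2T^2/N$. By (6.3), replacing $a_j^{(i)}$ by $a_j$ changes the exponent by at most $4|\xi|\Lambda$. The result is the characteristic function of $\Sigma(\nu)$. The same applies to $B_0$, and (7.3) follows. ∎

*Proof of Theorem 3.1.* On $\Omega$ we have $m\le2$, which gives the second claim.

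Let $\phi\in\mathcal F$. On $\mathcal G_i$ we have $b_i=P_{ii}$. Apply Lemma 7.3 to $H=\phi\big(B/(AB+|w|^2)\big)$. The parts outside $\mathcal K$ are $\lesssim\Lambda$, by (6.6) and the moment bounds on $\mathsf A,\mathsf B$. So on $\Omega$, uniformly in $\phi$,
$$\Big|\mathbb E_i\phi(b_i)-\int\phi\,\mathrm d\mathcal T(\nu,\nu')\Big|\lesssim\Lambda.$$
For $b\le T'$ we have $\phi(b)=\phi'(0)b+\int_0^{T'}\phi''(u)(b-u)_+\mathrm du$. Lemma 7.2, applied to each $(b_i-u)_+/T'$, therefore gives
$$\mathbb E\sup_{\phi\in\mathcal F}\Big|\frac1N\sum_i(1-\mathbb E_i)\phi(b_i)\Big|\lesssim\Phi.$$
The same estimates hold for the $a_i$. Together with (7.2), they show that the error (4.4) satisfies $\mathbb E[\mathcal E\mathbf 1_\Omega]\lesssim\Phi$. Proposition 4.2(ii) gives
$$\mathbb E\big[(\|\nu-\nu_*\|+\|\nu'-\nu_*\|)\mathbf 1_\Omega\big]\lesssim\Phi,\tag{7.4}$$
and hence $\mathbb E|m-m_*|\lesssim\Phi$.

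For $g$, project $R_{ii}$ onto the disk of radius $2/\tau$. This changes nothing on $\mathcal G_i$, so it costs $\lesssim\Lambda$ in $L^1$ by (6.6). Apply Lemma 7.2, and Lemma 7.3 with $H=\bar w/(AB+|w|^2)$. They show that $g=\bar z\,\mathsf E[1/\mathsf D]$ on $\Omega$, up to an error $\lesssim\Phi$ in $L^1$. By (7.4) and Lemma 4.1, $\mathbb E|g-g_*|\lesssim\Phi$.

Finally, $T\le N^{1/k}$, so it suffices to choose $k\ge k_1/\varepsilon$. ∎

## 8. The small singular values

We now prove Theorem 3.2. This section is independent of Sections 4–7, and its notation is local. The outline follows [23, 24]: almost null vectors are spread, and a row is unlikely to be orthogonal to a spread vector. The gain comes from using many shifts at once.

### 8.1 A Bernoulli decomposition

We need the following variant of the decomposition in [1].

**Lemma 8.1.** *There is $c_2\in(0,1/2]$ such that, for $1/N\le p\le c_2d/N$, we can write $M_{ij}=a_{ij}+\chi_{ij}b_{ij}$ with i.i.d. triples. Here $\chi_{ij}$ is Bernoulli$(p)$ and independent of $(a_{ij},b_{ij})$. Moreover, $|b_{ij}|\ge\frac14N^{-1/2}$ and $\mathbb E|b_{ij}|^2\le C$.*

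*Proof.* Choose $\omega\in\{\pm1,\pm\mathrm i\}$ so that $\zeta=\operatorname{Re}\omega x$ has variance at least $1/(2N)$. By the fourth moment bound and Cauchy–Schwarz, the event $E_1=\{\zeta\ge\frac12N^{-1/2}\}$ has probability at least $cd/N$, for a suitable sign of $\omega$. Since $\zeta$ is centered, Hölder's inequality shows that $E_2=\{\zeta\le0\}$ has probability at least $(\mathbb E\zeta^2)^2/(4\mathbb E\zeta^4)\ge cd/N$.

Let $\lambda$ be the law of $M_{11}$. For $\alpha\in[0,1]$, put
$$\lambda_1=\alpha\lambda(\cdot|E_1)+(1-\alpha)\lambda(\cdot|E_2),\qquad\lambda_0=\frac{\lambda-p\lambda_1}{1-p}.$$
These are probability measures if $c_2$ is small. By continuity, we can choose $\alpha$ with $\alpha=\lambda_0(E_0)$, where $E_0=\{\zeta\le\frac14N^{-1/2}\}$.

Draw $a$ from $\lambda_0$. Draw $a+b$ from $\lambda(\cdot|E_1)$ if $a\in E_0$, and from $\lambda(\cdot|E_2)$ otherwise. Then $a+b$ has law $\lambda_1$, $|b|\ge\frac14N^{-1/2}$ and $\mathbb E|b|^2\le C/(Np)$. ∎

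As a consequence, if $y$ is deterministic and $|y_j|\ge1/2$ for at least $s/3$ indices, then
$$\mathbb P\Big(\Big|\sum_jM_{ij}y_j\Big|\le\frac1N\Big)\le1-c\min\Big(1,\frac{ds}N\Big).\tag{8.1}$$
To see this, take $p=c_2d/N$ and select $n=\min(\lceil s/3\rceil,\lfloor1/p\rfloor)$ of these indices. Condition on everything except the corresponding $\chi_{ij}$. Either the zero pattern makes the sum larger than $1/N$ in modulus, or every pattern with a single one does. In both cases those patterns have probability at least $np/4$.

### 8.2 Spreading of almost invariant subspaces

Call a set $S$ of $s$ indices a *trap* if the following two conditions hold.

(a) All but at most $s/\log N$ of the rows $i\in S$ have a nonzero entry in a column of $S$.

(b) Some $y\in\mathbb C^S$ has at least $s/3$ coordinates of modulus at least $1$, and $|\sum_{j\in S}M_{ij}y_j|\le1/N$ for all $i\notin S$.

**Lemma 8.2.** *There is $c_3>0$ such that, for $s\le c_3N$, a trap of size $s$ exists with probability at most $e^{-s}$.*

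*Proof.* Put $h=\min(d,N/s)$ and $\varpi=\min(1,C_0ds/N)$. For a fixed $S$, condition (a) has probability at most $2^s\varpi^{s-s/\log N}\le(2e\varpi)^s$. Summing over $S$ gives at most $(Ch)^s$.

Condition (b) concerns other rows, so it is independent of (a). To bound it we use a convexity argument from [12], with the blocking device of [11]. For $\omega\in\{0,\pm1,\pm\mathrm i\}^S$ with at least $s/3$ nonzero entries, let
$$\mathcal C_\omega=\{y\in\mathbb C^S:\operatorname{Re}\omega_jy_j\ge1/2\text{ whenever }\omega_j\ne0\}.$$
Split the rows outside $S$ into $4s$ blocks, each of size at least $N/(10s)$. The inequalities in (b) define a closed convex set for each block.

If (b) holds, these sets have a common point with some $\mathcal C_\omega$. Let $y_*$ be the common point of least norm. Apply Helly's theorem in $\mathbb R^{2s}$ to the block sets together with $\mathcal C_\omega\cap\{\|y\|<\|y_*\|\}$. It shows that $y_*$ is already the point of least norm for $\mathcal C_\omega$ and some $2s$ of the blocks.

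Fix $\omega$ and these $2s$ blocks. The resulting point is independent of the other blocks, which contain at least $N/5$ rows. By (8.1), condition (b) has probability at most $5^s2^{4s}e^{-chs}$.

The total is $(Che^{-ch})^s$. This is at most $e^{-s}$ when $h$ exceeds a constant. ∎

Put $n_0=\lceil2\log^2N\rceil$. Let $4n_0+2\le L\le N$ and $L'=\lfloor L/(4n_0+2)\rfloor$. Let $z_1,\dots,z_L$ satisfy $\tau/2\le|z_l|\le2$, with mutual distances at least $N^{-C_f-6}$.

**Lemma 8.3.** *There is $C_*\ge1$ with the following property. Suppose that $\|M\|\le N^2$, that $M$ has no trap of size in $[L/2,c_3N]$, and that $\beta\le N^{-C_*L}$. Let $v^1,\dots,v^L$ be unit vectors with $\|(M-z_l)v^l\|\le\beta$. Let $W\subset\mathbb C^L$ be a subspace of dimension at most $L'$. Then, for at least $c_3N$ indices $j$, the vector $(v_j^1,\dots,v_j^L)$ is at distance more than $\beta$ from $W$.*

*Proof.* For $\alpha\in\mathbb C^L$ and integers $|u|\le n_0$, put $y^u=\sum_l\alpha_lz_l^uv^l$. Applying $\prod_{l'\ne l}(M-z_{l'})$ to $y^0$ gives $|\alpha_l|\le N^{CL}(\|y^0\|+\beta\|\alpha\|)$. Hence $\|\alpha\|\le N^{CL}\|y^0\|$ if $C_*$ is large.

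Impose the conditions $\sum_l\alpha_lz_l^uw_l=0$ for all $w\in W$ and $|u|\le n_0$. These are at most $L/2$ linear conditions. So the admissible vectors $y^0$ form a space of dimension at least $L/2$.

Choose for $y^0$ an extreme point of the $\ell^\infty$ unit ball of this space. It has at least $L/2$ coordinates of modulus one. Indeed, otherwise a nonzero vector of the space would vanish at all such coordinates, and $y^0$ would not be extreme.

Put $\vartheta=N^{-5}$. For large $C_*$ we have $\|My^u-y^{u+1}\|\le\vartheta^{n_0+1}$. We also have $|y_j^u|\le\vartheta^{n_0+1}$ whenever $(v_j^1,\dots,v_j^L)$ is within $\beta$ of $W$. Consider the increasing sets
$$S_n=\Big\{j:\max_{|u|\le n}|y_j^u|\ge\vartheta^n\Big\},\qquad0\le n\le n_0.$$
It suffices to show that $|S_{n_0}|\ge c_3N$. Suppose not. Then $|S_{n+1}|\le(1+1/\log N)|S_n|$ for some $n<n_0$. We show that $S=S_{n+1}$ is a trap, which is a contradiction because $|S|\ge|S_0|\ge L/2$.

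Let $i\in S_n$, and choose $|u|\le n$ with $|y_i^u|\ge\vartheta^n$. If row $i$ vanished on $S$, we would have $|(My^{u-1})_i|\le N^{5/2}\vartheta^{n+1}$, which is impossible. This gives (a).

Next let $y=\vartheta^{-n}\sum_{|u|\le n}\pm y^u$ with independent random signs. For each $j\in S_n$, we have $|y_j|\ge1$ with probability at least $1/2$. So some choice of signs gives at least $|S|/3$ such coordinates. For $i\notin S$,
$$\Big|\sum_{j\in S}M_{ij}y_j\Big|\le(2n_0+1)(2+N^{5/2})\vartheta\le\frac1N.$$
This gives (b). ∎

### 8.3 Proof of Theorem 3.2

Put $\beta=e^{-K/10}$ and $L=\lfloor K/(10C_*\log N)\rfloor$. We may assume $L\ge4n_0+2$, since otherwise the first bound is trivial. Then every fixed power of $N$ is smaller than $1/\beta$.

Put $z_l=z+lN^{-C_f-6}$ and $Y_l=M-z_l$ for $0\le l\le L$. Let $Y_l^{[i]}$ be $Y_l$ without row $i$. We index its $N$ right singular values increasingly, including the trivial zero.

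**Step 1: a good event.** Fix $M$ and $\operatorname{Im}z$. Consider the elementary symmetric functions $\mathsf e_1,\dots,\mathsf e_N$ of the eigenvalues of $Y_0^*Y_0$, and the $N$ determinants $\det(Y_0^{[i]}Y_0^{[i]*})$. Each is a nonzero polynomial in $\operatorname{Re}z$ of degree at most $2N$.

With probability at least $1-C/N$, the number $\operatorname{Re}z$ is at distance at least $N^{-C_f-3}$ from all their roots. Each polynomial then changes by a factor at most $2$ when $z$ is replaced by $z_l$.

The ratio $\mathsf e_j/\mathsf e_{j-1}$ is within a factor $N$ of the $j$-th largest eigenvalue. Also $\|Y_0^{-1}e_i\|^2=\det(Y_0^{[i]}Y_0^{[i]*})/\mathsf e_N$. Consequently,
$$\text{each }\sigma_j(Y_l)\text{ and each }\|Y_l^{-1}e_i\|\text{ varies with }l\text{ by a factor at most }4N^2.\tag{8.2}$$

Apply Lemma 8.1 with $p=5/(c_3^2N)$. In addition to (8.2), we require the following.

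- We have $\|M\|\le N^2$ and $|b_{ij}|\le N^2$ for all $i,j$.
- Neither $M$ nor $M^*$ has a trap of size in $[L/2,c_3N]$.
- Whenever $|I'|\ge c_3N/2$ and $|J|\ge c_3N$, some $(i,j)\in I'\times J$ has $\chi_{ij}=1$.

The last property fails with probability at most $4^Ne^{-5N/2}$. So all these properties hold outside an event of probability $C/L$.

In Steps 2 and 3 we assume them, together with $\sigma_q(Y_0)\le\beta^{10}\sigma_{q+1}(Y_0)$. By (8.2), $\sigma_q(Y_l)\le\beta^9\sigma_{q+1}(Y_l)$ for all $l$.

**Step 2: many rows can be removed.** Let $E_l$ and $E_l'$ be the projections onto the lowest $q$ right and left singular vectors of $Y_l$, for $1\le l\le L$.

Apply Lemma 8.3 to $M^*$, the lowest left singular vectors, and $W=0$. It gives a set $I$ of at least $c_3N$ indices $i$ such that $\|Y_l^{-1}e_i\|\ge\beta L^{-1/2}/\sigma_1(Y_l)$ for some $l$. By (8.2), the same holds for every $l$, up to a power of $N$. On the other hand,
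$$\|Y_l^{-1}e_i\|\le\frac{\|E_l'e_i\|}{\sigma_1(Y_l)}+\frac1{\sigma_{q+1}(Y_l)}.$$
Thus $\|E_l'e_i\|\ge\beta^2$ for all $i\in I$ and all $l$.

Let $i\in I$. If $E_ly=0$, then $Y_ly$ is orthogonal to $E_l'e_i$, so $\beta^2|(Y_ly)_i|\le\|Y_l^{[i]}y\|$. By the min-max principle, $\sigma_{q+1}(Y_l^{[i]})\ge\frac12\beta^2\sigma_{q+1}(Y_l)$.

Let $E_l^{[i]}$ be the projection onto the lowest $q$ right singular vectors of $Y_l^{[i]}$, taken to be zero if this subspace is not unique. It does not depend on row $i$. Since $\|Y_l^{[i]}E_l\|\le\sigma_q(Y_l)$, we obtain $\|E_l-E_l^{[i]}\|\le2\beta^7$.

Define vectors in $\mathbb C^{NL}$ by
$$\mathbf v_j=(e_j^*E_l)_l,\qquad\mathbf v_j^{[i]}=(e_j^*E_l^{[i]})_l,\qquad\mathbf y^{[i]}=(z_le_i^*E_l^{[i]})_l.$$
For $i\in I$ we have shown that
$$\|\mathbf v_j-\mathbf v_j^{[i]}\|\le\beta^6,\qquad\Big\|\sum_jM_{ij}\mathbf v_j^{[i]}-\mathbf y^{[i]}\Big\|=\big\|(e_i^*Y_lE_l^{[i]})_l\big\|\le\beta^6.\tag{8.3}$$

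**Step 3: many coordinates are distinct.** Say that $j$ and $j'$ are *$\delta$-related* for the family $(\mathbf v_j)$ if $\|b\mathbf v_j-b'\mathbf v_{j'}\|\le\delta$ for some scalars with $N^{-1}\le|b|,|b'|\le N^2$. Call $j$ *$\delta$-popular* if it has more than $N/L'$ relatives.

Choose a maximal family of $\beta^3$-popular indices whose sets of relatives are disjoint. It has at most $L'$ members, and every popular index shares a relative with one of them. So all popular $\mathbf v_j$ lie within $2N^4\beta^3\le\beta$ of a subspace of dimension at most $L'$.

Choose unit vectors $v^l$ in the range of $E_l$. The vector $(v_j^1,\dots,v_j^L)$ is the image of $\mathbf v_j$ under a linear contraction that does not depend on $j$. By Lemma 8.3, the set $J$ of indices that are not $\beta^3$-popular has at least $c_3N$ elements.

Let $J_i$ be the set of indices that are not $\beta^4$-popular for the family $(\mathbf v_j^{[i]})$. It does not depend on row $i$. By (8.3), $J\subset J_i$ for all $i\in I$.

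By the last property in Step 1, at least $c_3N/2$ indices $i\in I$ have $\chi_{ij}=1$ for some $j\in J$. Each of them satisfies the event
$$\mathcal E_i=\Big\{\Big\|\sum_jM_{ij}\mathbf v_j^{[i]}-\mathbf y^{[i]}\Big\|\le\beta^6,\quad\max_j|b_{ij}|\le N^2,\quad\chi_{ij}=1\text{ for some }j\in J_i\Big\}.$$

**Step 4: the probability of $\mathcal E_i$.** Condition on everything except $(\chi_{ij})_j$, and assume $\max_j|b_{ij}|\le N^2$. Put $\mathbf r=\sum_jM_{ij}\mathbf v_j^{[i]}-\mathbf y^{[i]}$. Switching $\chi_{ij}$ from one to zero gives
$$\mathbb P(\mathcal E_i)\le\sum_{j\in J_i}\mathbb P\big(\chi_{ij}=1,\ \|\mathbf r\|\le\beta^6\big)\le\frac p{1-p}\,\mathbb E\,\#\big\{j\in J_i:\|\mathbf r+b_{ij}\mathbf v_j^{[i]}\|\le\beta^6\big\}.$$
Any two indices in the last set are $\beta^4$-related, so it has at most $N/L'$ elements. Thus $\mathbb P(\mathcal E_i)\le C/L'$.

By Markov's inequality, at least $c_3N/2$ of the events $\mathcal E_i$ occur with probability at most $C/L'$. Since $L'\ge cK/\log^3N$, the first bound of the theorem follows.

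For the second bound, write $\varrho=\min_j|z-\mu_j|$. From $\sigma_1\sigma_N^{N-1}\ge\varrho^N$ we get $\log(\sigma_{q+1}/\sigma_q)\le N\log(\sigma_N/\varrho)$. Integrating over $z$ first gives $\mathbb E[\sigma_N/\varrho]\le N^C$. So the probability in the theorem is also at most $N^Ce^{-K/N}$, for every $K$. It is nonincreasing in $K$, and integrating the two tail bounds gives $C\log^4N$. ∎

## Appendix A. A moment estimate

The following form of Rosenthal's inequality is standard.

**Lemma A.1.** *Let $\psi$ be continuous and nondecreasing, with $\psi(0)=0$ and $\psi(2u)\le b\,\psi(u)$. Let $\xi_1,\dots,\xi_n$ be independent centered vectors in a Hilbert space, and put $\sigma^2=\sum_j\mathbb E\|\xi_j\|^2$. Then*
$$\mathbb E\psi\Big(\Big\|\sum_j\xi_j\Big\|\Big)\le C_b\Big(\psi(\sigma)+\sum_j\mathbb E\psi(\|\xi_j\|)\Big).$$

*Proof.* Let $S$ be the largest norm of a partial sum. We may assume that the right side is finite, and then so is $\mathbb E\psi(S)$. The Hoffmann-Jørgensen inequality (see [18] and [19, Proposition 6.7]) gives
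$$\mathbb P(S>4u)\le\mathbb P(S>u)^2+\mathbb P\big(\max_j\|\xi_j\|>u\big).$$
Kolmogorov's inequality gives $\mathbb P(S>u)\le\sigma^2/u^2$. Integrating against $\mathrm d\psi(u)$ over $u\ge2b\sigma$, we find
$$b^{-2}\,\mathbb E\psi(S)\le\mathbb E\psi(S/4)\le\psi(2b\sigma)+\frac{\mathbb E\psi(S)}{4b^2}+\sum_j\mathbb E\psi(\|\xi_j\|).$$
This proves the claim. ∎
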